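# Primitive objects in the Hall algebra of an arbitrary quiver

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the primitive objects of Lusztig's geometric Hall algebra for every quiver. A simple equivariant holonomic D-module occurs in no proper induction if and only if its singular support contains a simple module over the preprojective algebra. We deduce Hennecart's conjectural microlocal characterization of the canonical basis for quivers with loops. Over a finite field, we give an explicit projector onto the primitive elements of the Ringel–Hall algebra in every hyperbolic dimension vector.

## 1. Introduction

The Ringel–Hall algebra of a hereditary algebra is generated by its primitive elements [SV, DX], and a basic problem is to describe them. Hennecart [H1] did this in isotropic dimension vectors, and Deng and Li [DL] for all tame hereditary algebras. For wild quivers the known results are numerical. Davison, Hennecart and Schlegel Mejia [DHS], proving a conjecture of Bozec and Schiffmann [BoS], expressed the dimension of the primitive space through the intersection cohomology of moduli of preprojective modules. Their proof compares characters and does not identify the primitive objects.

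Primitive elements are the functions orthogonal to all products. In Lusztig's geometric Hall algebra [Lu], their counterparts are the simple sheaves that occur in no product. We characterize these for every quiver.

Let $Q$ be a finite quiver with vertex set $I$. Loops and oriented cycles are allowed. Let $E_d$ be the space of complex representations of dimension vector $d\neq0$, with its action of $GL_d=\prod GL(d_i)$. Points of $T^*E_d$ are representations $(x,x^*)$ of the doubled quiver. The zero fibre of the moment map $\mu$ consists of the modules over the preprojective algebra $\Pi$.

By a *sheaf* we mean an equivariant holonomic algebraic D-module. The regular ones correspond to equivariant perverse sheaves. The singular support $SS(F)$ of a sheaf lies in $\mu^{-1}(0)$, so it is a set of $\Pi$-modules. Write $\operatorname{Ind}$ for Lusztig's induction, and say that $F$ *occurs* in a complex if a shift of $F$ is a direct summand of it. A simple sheaf on $E_d$ is *primitive* if it occurs in no $\operatorname{Ind}N$ with $N$ a simple sheaf on $E_{b^1}\times\dots\times E_{b^s}$, where $s\ge2$ and all $b^k\ne0$.

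**Theorem A.** *A simple sheaf $F$ on $E_d$ is primitive if and only if $SS(F)$ contains a simple $\Pi$-module.*

In particular, primitive sheaves exist exactly when $d$ lies in Crawley-Boevey's set $\Sigma$ of dimension vectors of simple $\Pi$-modules. Indeed, if $(x,x^*)$ is simple, then the intersection complex of the orbit of $x$ is primitive.

The singular support also determines how an arbitrary simple sheaf is built from primitive ones. Primitive sheaves on products are defined in §2.

**Theorem B.** *Every simple sheaf $F$ on $E_d$ occurs in $\operatorname{Ind}N$ for a primitive sheaf $N$ on some $E_{b^1}\times\dots\times E_{b^s}$, $s\geq 1$, with $SS(N)\subset SS(F)$. If $F$ is regular, $N$ can be taken regular. For any such $N$, the $b^k$ are, up to order, the dimension vectors of the composition factors of any module of minimal length in $SS(F)$.*

Let $\Lambda^1$ be the set of $\Pi$-modules each of whose composition factors is supported at one vertex and has $x^*=0$. Let $\mathcal P^1$ be the set of simple perverse sheaves occurring in inductions of constant sheaves, with each $b^k$ supported at one vertex. Define $\Lambda^{\mathrm{nil},1}$ and $\mathcal P^{\mathrm{nil},1}$ in the same way, using $x=0$ and skyscraper sheaves at the origin. These sheaves give the canonical bases of Lusztig [Lu] and, when $Q$ has loops, of Bozec [Bo].

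**Theorem C.** *Let $Q$ be any quiver and let $\flat$ be $1$ or $(\mathrm{nil},1)$. A simple equivariant perverse sheaf belongs to $\mathcal P^\flat$ if and only if its singular support lies in $\Lambda^\flat$.*

Section 7 returns to finite fields. It gives an elementary formula for the projector onto primitive elements for wild hereditary algebras (Theorem D). It also shows that trace functions of primitive sheaves are asymptotically primitive elements.

**Previous results.** Without loops, Theorem C is a conjecture of Lusztig. Hennecart [H2] proved it for affine quivers, Webster [W] deduced it from an unpublished theorem of Baranovsky and Ginzburg, and a proof for all loop-free quivers is given in Fang's preprint [F]. With loops, Theorem C was conjectured in [H2] and proved there for one-vertex quivers. That paper also has conjectures for flags whose steps involve several vertices, which we do not treat. All these results concern sheaves with singular support in one fixed Lagrangian. For the Jordan quiver, Theorem A follows from Gunningham's work [Gu]. To our knowledge, Theorems A and B are otherwise new for wild quivers, as is Theorem C for general quivers with loops.

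**Method.** We compare the two direct images of the constant sheaf along the diagonal of the stack of representations. For $d\in\Sigma$, this shows that a primitive sheaf cannot miss any isotypic component. A Cohen–Macaulay estimate then shows that, if $SS(F)$ contains no simple module, either $F$ or its dual does miss one. The case $d\notin\Sigma$ uses Crawley-Boevey's classification.

The comparison of diagonals is inspired by the pseudo-identity functor of Drinfeld and Gaitsgory, as used in [GY]. The bimodule in §3 is related to [BGR]. The estimate in §4 is in the spirit of [BL, Lo].

## 2. Induction and restriction

Until §7 all varieties are complex. We use the standard operations on holonomic D-modules [HTT], omitting shifts where they play no role. The decomposition theorem holds for all semisimple holonomic modules [Mo]. Our groups are connected, so equivariance is a property, and it passes to subquotients. Stabilizers of quiver representations are also connected.

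Let $\langle\,,\rangle$ be the Euler form, $(\,,)$ its symmetrization, $e_i$ the coordinate vectors, and $p(d)=1-\langle d,d\rangle$. For a sequence $\mathbf d=(d^1,\dots,d^r)$ of nonzero dimension vectors, put
$$E=E_{\mathbf d}=\prod_j E_{d^j},\qquad G=G_{\mathbf d}=\prod_j (GL_{d^j}/\mathbb C^*).$$
Set $n=\dim E$, $g=\dim G$ and $p=n-g=\sum p(d^j)$. A point of $\mu^{-1}(0)\subset T^*E$ is *simple* if all its $r$ components are simple $\Pi$-modules.

A cocharacter $\lambda\ne1$ of $G$ defines weight subspaces $E^0,E^{>0},E^{\ge0}$, a parabolic subgroup $P$, and maps
$$G\times_PE^0\xleftarrow{\ \rho\ }G\times_PE^{\ge0}\xrightarrow{\ \pi\ }E .$$
Here $\rho$ is a smooth map with affine spaces as fibres, and $\pi$ is projective. We have $E^0=E_{\mathbf b}$ for a proper refinement $\mathbf b$ of $\mathbf d$, and sheaves on $G\times_PE^0$ are the same as sheaves on $E_{\mathbf b}$. Induction is $\operatorname{Ind}_\lambda=\pi_*\rho^*$. It is transitive, and its right adjoint is $\operatorname{Res}_\lambda=\rho_*\pi^!$.

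A simple sheaf on $E$ is *primitive* if it occurs in no $\operatorname{Ind}_\lambda N$ with $\lambda\neq1$ and $N$ a simple sheaf. We shall prove Theorem A in the following form.

**Theorem A′.** *A simple sheaf on $E_{\mathbf d}$ is primitive if and only if its singular support contains a simple point.*

We also need parameters. Let $Y$ be a smooth variety with trivial $G$-action. Consider the cohomology modules of all $\pi_*\rho^*K$, where $\lambda\ne1$ and $K$ is any bounded holonomic complex on $(G\times_PE^0)\times Y$. No equivariance is required of $K$. These modules generate a Serre subcategory. A holonomic complex on $E\times Y$ is *Eisenstein* if its cohomology lies in that subcategory.

**Lemma 2.1.**

1. *Eisenstein complexes are preserved by duality, by $f_*$ and $f^!$ for maps $f$ of parameter varieties, and by $!$-tensor product with holonomic complexes on $Y$.*
2. *A simple sheaf $F$ on $E$ is Eisenstein if and only if it is not primitive. In that case it occurs in some $\operatorname{Ind}_\lambda N$, with $N$ a composition factor of the cohomology of $\operatorname{Res}_\lambda F$.*
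3. *For a sheaf $F$ on $E$, we have $SS(\operatorname{Res}_\lambda F)\subset SS(F)\cap T^*E^0$.*
4. *Every point of $SS(\operatorname{Ind}_\lambda N)$ preserves a flag of the type defined by $\lambda$. In particular, it is not simple.*

*Proof.* (1) By the decomposition theorem, a simple Eisenstein module occurs in $\pi_*\rho^*K$ for some simple $K$. The listed operations commute with $\pi_*\rho^*$ up to shift.

(2) If $F$ is a retract of $\pi_*\rho^*K$, adjunction shows that the counit $\operatorname{Ind}_\lambda\operatorname{Res}_\lambda F\to F$ splits. The cohomology of $\operatorname{Res}_\lambda F$ is equivariant. Pass to its composition factors and apply the decomposition theorem. The converse is clear.

(3) On $E^0$, the restriction is computed by the Koszul complex of $F$ for the following commuting operators: the coordinates on $E^{<0}$ and the constant vector fields along $E^{>0}$. Their symbols cut out $(T^*E)^{\ge0}$.

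Choose a $G$-stable good filtration of $F$. The Koszul homology of $\operatorname{gr}F$ is a finitely generated graded $\mathbb C[(T^*E)^{\ge0}]$-module, supported in $SS(F)$. Each $\lambda$-weight component is therefore finite over $\mathbb C[T^*E^0]$. It is supported on limits $\lim_{t\to0}\lambda(t)z$ with $z\in SS(F)$, and these lie in $SS(F)\cap T^*E^0$. In each weight, the associated graded of the Koszul homology of $F$ is a subquotient of this module.

(4) By the singular support estimate for proper direct images, such a point is conjugate to some $(x,x^*)$ with $x\in E^{\ge0}$ and $x^*\perp E^{>0}$. Hence it lies in $G\cdot(T^*E)^{\ge0}$. ∎

## 3. The diagonal

Let $a:G\times E\to E\times E$ be the map $(h,x)\mapsto(hx,x)$. Put
$$\mathcal K_!=a_!\mathbb C[n+g],\qquad \mathcal K_*=a_*\mathbb C[n+g],\qquad \mathcal R={}^pH^0(\mathcal K_*).$$
We regard the second copy of $E$ as the parameter variety. We view $\mathcal R$ as a regular holonomic D-module, and hence as a bimodule over the Weyl algebra $D=D(E)$.

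**Proposition 3.1.** *The quotient $\mathcal R/\operatorname{soc}\mathcal R$ is Eisenstein.*

*Proof.* Choose a faithful representation $V$ of $G$. Embed $G$ in
$$\mathbb P(\operatorname{End}(\mathbb C\oplus V))\times \operatorname{Gr}_n(E\oplus E)\times \operatorname{Gr}_g(\mathfrak g\oplus\mathfrak g)$$
by sending $h$ to $[1\oplus h]$ and the graphs $\{(hx,x)\}$ and $\{(\operatorname{Ad}_h\xi,\xi)\}$. The closure $\bar G$ is a projective $G\times G$-variety, and $j:G\hookrightarrow\bar G$ is open.

Let $\tau:\mathcal V\to\bar G$ be the tautological subbundle of $E\oplus E$. The projection $\bar a:\mathcal V\to E\times E$ is proper and extends $a$. By smooth base change, the cone of $\mathcal K_!\to\mathcal K_*$ is $\bar a_!\tau^*B$. Here $B$ is a shift of the cone of $j_!\mathbb C\to j_*\mathbb C$, so it is supported on $\bar G\setminus G$.

By the Cartan–Iwahori decomposition of $G(\mathbb C((t)))$, every boundary orbit $O$ contains a point $b_\lambda=\lim_{t\to\infty}\lambda(t)$ with $\lambda\ne1$. There are thus countably many orbits, hence finitely many. Taking the limit of the graphs weight by weight gives
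$$E^{>0}\oplus0\ \subset\ \mathcal V_{b_\lambda}\ \subset\ E^{\ge0}\oplus E .$$
The limit subspace of $\mathfrak g\oplus\mathfrak g$ has first projection $\operatorname{Lie}P$. So the stabilizer of $b_\lambda$ lies in $P\times G$, and $(h_1,h_2)b_\lambda\mapsto h_1P$ defines a map $O\to G/P$.

It follows that over $O$ the map $\bar a$ factors through
$$\mathcal V|_O\longrightarrow (G\times_PE^{\ge0})\times E.$$
This map is the base change along $\rho$ of a map $\mathcal V|_O/\mathcal N\to(G\times_PE^0)\times E$, where $\mathcal N$ is the subbundle with fibres $h_1E^{>0}\oplus0$. The complex $\tau^*(B|_O)$ is pulled back from $\mathcal V|_O/\mathcal N$, so its $!$-image has the form $\pi_*\rho^*K$. Filtering $B$ by orbits shows that the cone is Eisenstein.

Thus the cokernel of ${}^pH^0(\mathcal K_!)\to\mathcal R$ is Eisenstein. As mixed Hodge modules, the source has weights $\le n+g$ and the target has weights $\ge n+g$. The image is therefore pure, hence semisimple [Sa]. ∎

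**Lemma 3.2.** *For each sheaf $F$ on $E\times Y$ there is a natural surjection $\mathcal R\otimes_DF\to F$. For each irreducible representation $V$ of $G$, some element $e_V\in\mathcal R$ acts on every $F$ as the $V$-isotypic projector. If a sub-bimodule $J\subset\mathcal R$ kills $F$ and $\mathcal R/J$ is Eisenstein, then $F$ is Eisenstein.*

*Proof.* Factor $a$ as the closed embedding $(h,x)\mapsto(h,hx,x)$ followed by the projection along $G$. The delta module of the diagonal of $E$ is the bimodule $D$. Hence the direct image under the embedding is the space $\mathcal B$ of families of operators
$$h\longmapsto h\circ u(h),\qquad u\in\mathbb C[G]\otimes D.$$
On this space $D$ acts by left and right composition, and vector fields on $G$ act by differentiating the family. Therefore $\mathcal R=\mathcal B/\mathfrak g\mathcal B$, where $\mathfrak g$ acts by invariant vector fields on $G$.

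Let such a family act on $F$ by $v\mapsto\int h\,u(h)v\,dh$, integrating over a maximal compact subgroup. The derivative of the $G$-action on $F$ is the action through $\mathfrak g\to D$. So derivatives of families integrate to zero, and the action descends to $\mathcal R$. It is compatible with both actions of $D$. The function $u(h)=\dim V\cdot\chi_V(h^{-1})$ gives $e_V$, and the existence of these projectors implies surjectivity.

Finally, $F$ is a quotient of $(\mathcal R/J)\otimes_DF$. The derived tensor product is obtained from $\mathcal R/J$ by pulling back to $E\times(E\times Y)$, tensoring with $F$, and pushing forward along $E\times Y\to Y$. Apply Lemma 2.1(1). ∎

For an irreducible $G$-stable subvariety $Z\subset E$, let $\nu(Z)$ be its number of parameters, that is, the codimension of a general orbit in $Z$.

**Lemma 3.3.** *Suppose that $\nu(Z)\le p$ for all $Z$. Then every simple submodule of $\mathcal R$ has support $\overline{a(G\times Z)}$ for some $Z$ with $\nu(Z)=p$.*

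*Proof.* The stalks of $\mathcal K_!$ vanish outside the image of $a$, and the stalk at $(hx,x)$ is $H^*_c(G_x)[n+g]$. Let $S$ be an irreducible closed $G\times G$-stable subset along which the general stalk is nonzero. Then $S=\overline{a(G\times Z)}$ for some $Z$. If $k$ is the general stabilizer dimension on $Z$, then $\dim S=\nu(Z)+2(g-k)$. So the general stalk lies in degrees at most
$$2k-n-g=-\dim S+\nu(Z)-p.$$
Hence $\mathcal K_!\in{}^pD^{\le0}$.

A simple submodule of $\mathcal R$ with support $S$ dualizes to a simple quotient of ${}^pH^0(\mathcal K_!)$. The map from $\mathcal K_!$ to this quotient has cone in ${}^pD^{\le-1}$. It is therefore surjective on general stalks along $S$ in degree $-\dim S$. This forces $\nu(Z)=p$. ∎

## 4. Dimension vectors in Σ

In this section all $d^j$ lie in $\Sigma$. We use two known results.

- By [CB, Theorem 1.2], $d\in\Sigma$ if and only if $d$ is a positive root and $p(d)>\sum p(b^k)$ for every decomposition of $d$ into at least two positive roots. Moreover, $\mu^{-1}(0)$ is then a reduced irreducible complete intersection of dimension $n+p$, whose general point is simple.
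- The quotient $\mathcal M=\mu^{-1}(0)/\!/G$, of dimension $2p$, has symplectic singularities [BeS, Theorem 1.2]. It is therefore Cohen–Macaulay [Be].

Let $\kappa:\mu^{-1}(0)\to\mathcal M$ be the quotient map, $\omega$ the canonical bundle of $E$, and $\mathbb D$ the duality on holonomic modules.

**Proposition 4.1.** *If $F$ is primitive, then $F^G\ne0$ and $(\omega\otimes\mathbb DF)^G\ne0$.*

*Proof.* The fibre of $\mu^{-1}(0)\to E$ at $x$ is the conormal space to the orbit of $x$. So the preimage of $Z$ has dimension at least $n+\nu(Z)$. By irreducibility, $\nu(Z)\le p$, with equality only for dense $Z$. It follows that the general stabilizer in $E$ is finite, hence trivial.

Thus $a$ is birational onto its image, and $\mathcal R$ has exactly one composition factor with support $\overline{\operatorname{im}a}$. By Lemma 3.3, its socle is simple.

If the annihilator of $F$ in $\mathcal R$ were nonzero, it would contain the socle. Then $F$ would be Eisenstein by Proposition 3.1 and Lemma 3.2. So $\mathcal R$ acts faithfully on $F$. Using the elements $e_V$, we see that $F$ contains every irreducible representation of $G$ that appears in any sheaf on $E$. The same holds for the primitive sheaf $\mathbb DF$. Since $\mathbb C[E]^G\ne0$ and $(\omega\otimes\delta_0)^G\ne0$, where $\delta_0$ is the delta module at the origin, both claims follow. ∎

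**Lemma 4.2.** *Let $\Lambda\subset\mu^{-1}(0)$ be closed, $G$-stable and isotropic. Then $\kappa^{-1}\kappa(\Lambda)$ is isotropic. If $\Lambda$ has no simple point, then $\dim\kappa(\Lambda)<p$.*

*Proof.* Recall that subvarieties of isotropic varieties are isotropic [CG, §1.3]. By the Hilbert–Mumford criterion, $\kappa^{-1}\kappa(\Lambda)$ is a finite union of sets $G\cdot\Lambda_\lambda$, where
$$\Lambda_\lambda=\{z\in\mu^{-1}(0):\lim_{t\to0}\lambda(t)z\in\Lambda\}$$
and $\lambda=1$ is allowed. On $(T^*E)^{\ge0}$ the symplectic form is pulled back from $T^*E^0$, so $\Lambda_\lambda$ is isotropic. Since $\Lambda_\lambda\subset\mu^{-1}(0)$, its $G$-saturation is also isotropic.

Suppose that $\Lambda$ has no simple point. Every point of $\kappa(\Lambda)$ has a semisimple representative in $\Lambda$. This representative is conjugate to a simple point of $T^*E_{\mathbf b}$ for a proper refinement $\mathbf b$ of $\mathbf d$. The simple points of $\Lambda\cap T^*E_{\mathbf b}$ form an isotropic subvariety, of dimension at most $\dim E_{\mathbf b}$, on which $G_{\mathbf b}$ acts freely. Its image in $\mathcal M$ therefore has dimension at most $\sum p(b^k)<p$. ∎

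**Proposition 4.3.** *Let $F$ be a simple sheaf with no simple point in $SS(F)$. If $F^G\ne0$, then $(\omega\otimes\mathbb DF)^G=0$.*

*Proof.* Put $\mathsf P=D/D\mathfrak g$ and $A=\mathsf P^G$, so that $\mathsf P$ is a $(D,A)$-bimodule. Give $D$ the order filtration. The components of $\mu$ form a regular sequence. Hence the Chevalley–Eilenberg complex $D\otimes\bigwedge^\bullet\mathfrak g$ resolves $\mathsf P$, and
$$\operatorname{gr}\mathsf P=\mathbb C[\mu^{-1}(0)],\qquad\operatorname{gr}A=\mathbb C[\mathcal M].$$

For a sheaf $N$ we have $R\operatorname{Hom}_D(N,D)=(\omega\otimes\mathbb DN)[-n]$. Therefore $\operatorname{Ext}^i_D(N,\mathsf P)=H_{n-i}(\mathfrak g,\omega\otimes\mathbb DN)$. Since $n-p=\dim\mathfrak g$,
$$\operatorname{Ext}^i_D(N,\mathsf P)=0\quad(i<p),\qquad \operatorname{Ext}^p_D(N,\mathsf P)=(\omega\otimes\mathbb DN)^G. \tag{1}$$

Let $M=F^G$. A $G$-stable good filtration of $F$ gives a good filtration of the $A$-module $M$, with $\operatorname{gr}M$ supported in $\kappa(SS(F))$. By Lemma 4.2 this support has codimension greater than $p$ in $\mathcal M$. As $\mathcal M$ is Cohen–Macaulay, passing to associated graded modules gives
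$$\operatorname{Ext}^i_A(M,A)=0\qquad(i\le p). \tag{2}$$

Put $C=\mathsf P\otimes^L_AM$. Since $\mathsf P$ is a rational $G$-module,
$$\operatorname{Ext}^j_D(\mathsf P,\mathsf P)=H^j(\mathfrak g,\mathsf P)=H^j(\mathfrak g)\otimes A.$$
The action of $A$ through the first argument is left multiplication, as one sees by lifting it to the action of $D^G$ on the resolution. So these are finite free $A$-modules. The identity
$$R\operatorname{Hom}_D(C,\mathsf P)=R\operatorname{Hom}_A(M,R\operatorname{Hom}_D(\mathsf P,\mathsf P))$$
and (2) now give $\operatorname{Ext}^p_D(C,\mathsf P)=0$.

Each cohomology module of $C$ is equivariant. It has a good filtration whose associated graded is a subquotient of some $\operatorname{Tor}^{\operatorname{gr}A}_j(\operatorname{gr}\mathsf P,\operatorname{gr}M)$. Its singular support thus lies in $\kappa^{-1}\kappa(SS(F))$, so it is holonomic by Lemma 4.2.

Because $F$ is simple and $M\ne0$, the map $\mathsf P\otimes_AM\to F$ is onto. So the cone $C'$ of $C\to F$ has holonomic cohomology in degrees $\le-1$. By (1), $\operatorname{Ext}^p_D(C',\mathsf P)=0$. The exact sequence
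$$\operatorname{Ext}^p_D(C',\mathsf P)\to\operatorname{Ext}^p_D(F,\mathsf P)\to\operatorname{Ext}^p_D(C,\mathsf P)$$
shows that the middle term vanishes. Apply (1) to $F$. ∎

## 5. Dimension vectors outside Σ

**Proposition 5.1.** *If $d\notin\Sigma$, then every sheaf on $E_d\times Y$ is Eisenstein.*

We may assume that $d$ has full support. We may also choose the orientation of $Q$ freely. Indeed, partial Fourier transform reverses arrows, preserves equivariance and holonomicity, and commutes with the functors $\pi_*\rho^*$. The last assertion is [Lu, Theorem 5.4]. Its proof uses only the compatibility of Fourier transform with base change and with maps of vector bundles, so it applies to D-modules with parameters.

### A criterion

Let $0\ne X'\subsetneq X$ be representations of $Q$, with $\dim X=d$, and put $X''=X/X'$. Let $W\subset G\times_PE^{\ge0}$ be the smooth variety of pairs $(x,U)$, where $U$ is a subrepresentation of $x$ with $U\cong X'$ and $x/U\cong X''$. Let $W^0\subset W$ be the orbit of $(X,X')$. The fibre of $W^0$ over $X$ is $\Gamma=\operatorname{Aut}(X)\cdot X'$.

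Call $X'$ *admissible* if $\Gamma$ is projective and the normal bundle of $W^0$ in $W$ has rank $\dim\Gamma$ and nonzero Euler number on $\Gamma$. For example, $X'$ is admissible, with $\Gamma$ a point, under the following condition.

> (†) $X'$ is stable under $\operatorname{Aut}X$, and the class of $X$ has a dense orbit in $\operatorname{Ext}^1(X'',X')$ under $\operatorname{Aut}X'\times\operatorname{Aut}X''$.

**Lemma 5.2.** *Let $F$ be a simple sheaf on $E\times Y$. If $X$ has an admissible subrepresentation for a general point $(X,y)$ of the support of $F$, then $F$ is Eisenstein.*

*Proof.* On a smooth invariant dense open subset $Z$ of its support, $F$ is given by an equivariant connection $\mathcal L$. Admissibility is a constructible condition. We can therefore choose a smooth irreducible variety $T$, quasi-finite and dominant over the rational quotient $Z/G$, with a family of points $(X_t,y_t)\in Z$ and admissible subrepresentations $X'_t\subset X_t$.

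After shrinking $T$, the orbits $G\cdot X_t$ form a smooth family $Z_T\subset E\times T$, and the varieties above form smooth families $W^0_T\subset W_T$. We may also assume that $W^0_T\to Z_T$ is smooth and projective, of relative dimension $f$. Let $h:W_T\to E\times T$ be the projection. As $W_T$ is a union of fibres of $\rho$, the complex $h_!\mathbb C_{W_T}$ is Eisenstein.

Work over the complement of $\bar Z_T\setminus Z_T$. There $W_T^0$ is proper, hence closed in $W_T$. Pullback, the Gysin map, restriction, and integration along fibres give
$$\mathbb C_{Z_T}[-2f]\to h_!\mathbb C_{W^0_T}[-2f]\to h_!\mathbb C_{W_T}\to h_!\mathbb C_{W^0_T}\to\mathbb C_{Z_T}[-2f]. \tag{3}$$
The composite is multiplication by the nonzero Euler number. Hence $IC(\bar Z_T)$ is a composition factor of the perverse cohomology of $h_!\mathbb C_{W_T}$, and so it is Eisenstein.

Let $\mathcal L_T$ be the pullback of $\mathcal L$ to $T$. The pullbacks of $\mathcal L$ and $\mathcal L_T$ to $Z_T$ are isomorphic, because they are isomorphic on $G\times T$ and $G\times T\to Z_T$ is smooth with connected fibres.

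Now push $IC(\bar Z_T)\otimes\mathcal L_T$ forward along $T\to Y$. The result is Eisenstein by Lemma 2.1(1). Over a dense open subset of $Z$ the map $\bar Z_T\to\bar Z$ is finite étale, so there the result contains $\mathcal L$ as a summand. Thus $F$ is a composition factor of its cohomology. ∎

We record one source of (†).

> (‡) Suppose that $X$ is an extension of $X_2\neq0$ by $X_1\neq0$, with no nonzero maps between $X_1$ and $X_2$ in either direction. Suppose also that $\operatorname{Ext}^1(X_1,X_2)=0$ and $\dim\operatorname{Ext}^1(X_2,X_1)\le1$. Then (†) holds for $X_1$ if the extension does not split, and for $X_2$ if it does.

### Proof of Proposition 5.1

Let $F$ be a simple sheaf. If $Q$ is disconnected, (‡) applies to every $X$. So assume that $Q$ is connected.

**Case 0: $(d,e_i)>0$ for some $i$.** Then $i$ has no loops, and we make it a sink. Put $c=d_i$. If $d=ce_i$, then $c\ge2$, the space $E$ is a point, and $F$ occurs in $\pi_*\pi^*F$ with $G/P=\mathbb P^{c-1}$.

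Otherwise, let $x_i:H\to\mathbb C^c$ be the sum of the maps into $i$. By assumption $\dim H<2c$. Suppose that $x_i$ is not onto at a general point of the support of $F$. Replacing the space at $i$ by the image of $x_i$ gives a subrepresentation with projective quotient, and it satisfies (†).

In the remaining case, $F$ is nonzero on the open set $E^\circ$ where $x_i$ is onto. We use the standard $\mathfrak{sl}_2$ argument on Grassmannians. The restriction of $F$ descends along the $GL(c)$-quotient to a module $\bar F$ on $\operatorname{Gr}_k(H)$, where $k=\dim H-c\le c-1$. Here the other arrows and $Y$ are treated as parameters. Let $\mathsf e$ be the pull-push functor from $\operatorname{Gr}_k(H)$ to $\operatorname{Gr}_{k+1}(H)$ along the incidence variety, and let $\mathsf f$ be the one in the other direction.

The kernel of $\mathsf{fe}$ is the direct image of the constant sheaf on the smooth projective variety $\{K_1,K_2\subset K'\}$. The locus $K_1=K_2$ is a $\mathbb P^{c-1}$-bundle over the diagonal, and its normal bundle is $\mathcal O(-1)^k$ on each fibre. Apply (3), inserting the $(c-1-k)$-th power of the hyperplane class before integrating. This shows that the constant sheaf on the diagonal occurs in the kernel. Hence $\bar F$ occurs in $\mathsf{fe}\bar F$.

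Now take $\lambda$ so that $G\times_PE^{\ge0}$ consists of pairs $(x,\ell)$ with $\ell\subset\mathbb C^c$ a line. The subspace $K'=x_i^{-1}(\ell)$ depends only on $\rho(x,\ell)$. By base change, the pullback of $\mathsf f(\mathsf e\bar F)$ to $E^\circ$ is the restriction of a complex $\pi_*\rho^*K$. So $F$ is Eisenstein.

If Case 0 does not apply, then $d$ lies in the fundamental region. By [CB, Theorem 8.1], one of the following holds.

- **(I)** $Q$ is extended Dynkin, with minimal imaginary root $\delta$, and $d=m\delta$ with $m\ge2$.
- **(II)** $I=\mathcal J\sqcup\mathcal K$, a unique arrow joins the two parts, and its endpoints $j\in\mathcal J$ and $k\in\mathcal K$ have $d_j=d_k=1$.
- **(III)** There is such a partition and arrow with $d_j=1$, the quiver on $\mathcal K$ is extended Dynkin with $\delta_k=1$, and $d|_{\mathcal K}=m\delta$ with $m\ge2$.

**Case I.** We show that every $X$ has an admissible subrepresentation. Take $Q$ acyclic unless it is the Jordan quiver, all of whose representations we call regular. The regular representations form a product of tubes. Each tube is equivalent to the nilpotent representations of a cyclic quiver. The dimension vectors of its simple objects $S_1,\dots,S_r$ are linearly independent and sum to $\delta$.

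If $X$ is not regular, then it has both preprojective and preinjective summands, because its defect is zero. The sum of its non-preprojective summands satisfies (†). If $X$ is regular and meets several tubes, its component in one tube satisfies (†).

Suppose that $X$ lies in one tube and is not semisimple there. Let $X'$ be its radical in the tube. The extensions of $X''$ by $X'$ whose middle term has radical $X'$ form a nonempty open set. An object of a tube is a sum of uniserial objects, so it is determined by its radical and its top. This open set is therefore a single orbit, and (†) holds.

It remains to treat $X=R^{\oplus m}$, where $R=\bigoplus S_j$. Take $X'=R$. Then $\Gamma=(\mathbb P^{m-1})^r$, with tautological lines $L_j$ and hyperplane classes $h_j$. The normal bundle has fibre
$$\operatorname{Ext}^1(X/U,U)=\bigoplus_{j\in\mathbb Z/r}\operatorname{Hom}(\mathbb C^m/L_j,L_{j+1}).$$
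Its rank is $r(m-1)=\dim\Gamma$, and its Euler number is
$$\pm\int_\Gamma\ \prod_j\ \sum_{s=0}^{m-1}h_j^s\,h_{j+1}^{m-1-s}=\pm m\ne0.$$

**Case II.** Apply (‡) to the restrictions of $X$ to $\mathcal J$ and $\mathcal K$.

**Case III.** We use only cocharacters supported on $\mathcal K$, and move the arrows inside $\mathcal J$ into the parameter variety. So we may assume that $\mathcal J=\{j\}$ has no loops, that the arrow is $j\to k$, and that $d=e_j+m\delta$. Then $p=m$. By Proposition 3.1, and Lemma 3.2 with $J=0$, it suffices to show that $\operatorname{soc}\mathcal R$ is Eisenstein.

By Kac's theorem [Ka, §1.10], indecomposables exist only for roots $\beta$. They depend on $p(\beta)$ parameters, and exactly one family attains this number. Let the indecomposable summands of $X$ have dimension vectors $e_j+\beta_0,\beta_1,\dots,\beta_s$. Then
$$p(e_j+\beta_0)=(\beta_0)_k-\langle\beta_0,\beta_0\rangle,\qquad p(\beta_t)\le(\beta_t)_k\quad(t\ge1).$$
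Summing gives $\nu(Z)\le m$ for every $Z$.

Equality forces $\beta_0=l\delta$ for some $l\geq0$. It also forces every other $\beta_t$ to be either $\delta$ or a real root vanishing at $k$. The latter cannot occur, since their sum would be a multiple of $\delta$ vanishing at $k$. Moreover, the summands must vary independently in their top-dimensional families.

For $e_j+l\delta$, that family consists of the sums of $l$ distinct homogeneous simple regular representations, together with a vector at $k$ that has a nonzero component in each. Consequently, if $\nu(Z)=m$, then a general $X\in Z$ has $X|_{\mathcal K}=R_1\oplus\dots\oplus R_m$ with pairwise non-isomorphic homogeneous simple regular summands.

There are no nonzero maps between $R_1$ and $X/R_1$. Also $\langle\delta,d-\delta\rangle=0$ and $\langle d-\delta,\delta\rangle=-1$. So (‡) applies. By Lemmas 3.3 and 5.2, every simple submodule of $\mathcal R$ is Eisenstein. ∎

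## 6. Proofs of the main theorems

**Proof of Theorems A and A′.** If $SS(F)$ contains a simple point, then $F$ is primitive by Lemma 2.1(4). Conversely, let $F$ be primitive. Proposition 5.1, with the other factors as parameters, shows that every $d^j$ lies in $\Sigma$. Propositions 4.1 and 4.3 then show that $SS(F)$ contains a simple point. ∎

**Proof of Theorem B.** Apply Lemma 2.1(2) and (3) repeatedly. The process stops, because each step refines the sequence of dimension vectors. Transitivity of induction gives the required $N$, and restriction preserves regularity.

By Theorem A′, $SS(N)$ contains a simple point, so $SS(F)$ contains a module of length $s$. By Lemma 2.1(4), every module in $SS(F)$ has a filtration with subquotients of dimensions $b^1,\dots,b^s$. The last assertion follows. ∎

**Proof of Theorem C.** Sheaves in $\mathcal P^\flat$ have singular support in $\Lambda^\flat$, by the estimate for proper direct images (see [H2]). For the converse, let $SS(F)\subset\Lambda^1$ and take a regular $N$ as in Theorem B. We show that $N$ is constant.

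Since $SS(N)$ contains a simple point, each $b^k$ is supported at one vertex, and this point has the form $(x,0)$. Here $x$ lies in $E^{\mathrm{s}}=\prod_kE^{\mathrm{s}}_{b^k}$, the locus of tuples of simple $Q$-representations. Every point of $SS(N)$ over $E^{\mathrm s}$ is simple, and therefore has $x^*=0$. So $N|_{E^{\mathrm s}}$ is a nonzero irreducible local system. It is an external product, hence $N=\boxtimes_k N_k$ with $SS(N_k)\subset\Lambda^1$.

Consider one factor, with $\ell$ loops and dimension $c$. If $c=1$, the simple locus is an affine space. If $c\ge2$, then $\ell\ge2$, and the non-simple locus has codimension at least $(\ell-1)(c-1)$. Unless $\ell=c=2$, the simple locus is thus simply connected, and $N_k$ is constant.

Let $\ell=c=2$. The simple locus is $\{f\ne0\}$, where $f=\det[x_1,x_2]$. Its quotient by $PGL_2$ is the product of $\mathbb A^2$ and the space of nondegenerate symmetric $2\times2$ matrices. The coordinates are the two traces and the Gram matrix of the traceless parts. This quotient has fundamental group $\mathbb Z$, so the local system is that of $f^\alpha$ for some $\alpha\in\mathbb C$.

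Work near a pair of diagonal matrices in which $x_1$ has distinct eigenvalues. After diagonalizing $x_1$, the function $f$ is a unit times $uv$, where $u,v$ are the off-diagonal entries of $x_2$. If $\alpha\notin\mathbb Z$, then $SS(N_k)$ contains the conormal space to $\{u=v=0\}$. A general such covector gives a simple $\Pi$-module with $x^*\ne0$, which is impossible. So $N_k$ is constant, and $F\in\mathcal P^1$.

Finally, let $SS(F)\subset\Lambda^{\mathrm{nil},1}$. The symbol of the Euler field vanishes on $SS(N)$, so $N$ is monodromic. Its Fourier–Sato transform has the same singular support, with $x$ and $x^*$ exchanged up to sign [KS, §5.5]. The argument above shows that this transform is constant. Hence $N$ is the skyscraper sheaf at the origin. ∎

## 7. Primitive elements over a finite field

Let $\mathcal H$ be the twisted Ringel–Hall algebra of a quiver with automorphism over $\mathbb F_q$, as in [DL, §2]. This covers all finite-dimensional hereditary algebras. We use the following facts [Gr, SV, DX].

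- $\mathcal H$ is a braided bialgebra, with braiding $q^{(\alpha,\beta)/2}$. Its product and coproduct are adjoint for Green's form.
- The primitive elements generate $\mathcal H$. In each degree they form the orthogonal complement of the proper products.
- The degree of a primitive element is some $e_i$, or it lies in the fundamental set $\mathcal F$ of nonzero vectors $d$ with connected support and $(d,e_i)\le0$ for all $i$.

In positive degrees the antipode is
$$S=\sum_{k\ge1}(-1)^k\,m^{(k)}\bar\Delta^{(k)},$$
where $\bar\Delta^{(k)}$ is the coproduct into $k$ factors of nonzero degree and $m^{(k)}$ is the product. It is self-adjoint, and its matrix entries are explicit in terms of Hall numbers. Let $|d|$ be the $\mathbb F_q$-dimension of a module of dimension vector $d$. The next result is a version of the usual Casimir argument.

**Theorem D.** *Let $d\in\mathcal F$ with $(d,d)<0$. An element $x\in\mathcal H_d$ is primitive if and only if $Sx=-x$. The orthogonal projector onto the primitive elements is*
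$$\mathrm{pr}_d=\prod_{k=1}^{|d|-(d,d)/2}\frac{q^kS^2-1}{q^k-1}.$$

*Proof.* The antipode is $-1$ on primitive elements, and $S(xy)=q^{(\deg x,\deg y)/2}S(y)S(x)$. So on a product of $r\ge2$ primitive elements of degrees $\beta_1,\dots,\beta_r$ with sum $d$, the operator $S^2$ acts by $q^{-k}$, where $k$ is the integer given by
$$2k=-\sum_j(\beta_j,d-\beta_j)=\sum_j(\beta_j,\beta_j)-(d,d)\le2|d|-(d,d).$$
If $\beta_j$ is a real simple root, then $(\beta_j,d-\beta_j)<0$. If $\beta_j\in\mathcal F$, then $(\beta_j,d-\beta_j)\le0$. Thus $k\ge0$.

Suppose that $k=0$. Then every $\beta_j$ lies in $\mathcal F$, and $(\beta_j,e_i)=0$ for all $i$ in the support of $d-\beta_j$. Since $d$ has connected support, every $\beta_j$ must have the same support as $d$. Then $(\beta_j,d)=0$ for all $j$, which contradicts $(d,d)<0$. So $k\ge1$ on all these products. They span the orthogonal complement of the primitive elements, and both assertions follow. ∎

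The two notions of primitivity are related as follows. The definition of a primitive sheaf makes sense for $\ell$-adic perverse sheaves, and we fix an isomorphism $\bar{\mathbb Q}_\ell\cong\mathbb C$.

**Proposition 7.1.** *Let $Q$ be a quiver and let $d$ be as in Theorem D. Let $F$ be a pure equivariant perverse sheaf on $E_d$ over $\mathbb F_q$ that is geometrically simple and primitive. Let $f_s$ be its trace function over $\mathbb F_{q^s}$. Then*
$$\|f_s-\mathrm{pr}_df_s\|\,/\,\|f_s\|\longrightarrow0$$
*as $s\to\infty$ through the multiples of a suitable integer.*

*Proof.* Normalize $F$ to have weight zero. Use the norm $\|f\|^2=\sum_{x\in E_d(\mathbb F_{q^s})}|f(x)|^2$, which is proportional to Green's. Trace functions of geometrically distinct simple perverse sheaves of weight zero are asymptotically orthonormal [Kz, §1.7].

The function $Sf_s+f_s$ is a combination of trace functions of complexes $\operatorname{Ind}\operatorname{Res}F$. After a finite extension of the base field, it therefore lies in the span of the trace functions of a fixed finite set of non-primitive simple sheaves. Since $\|S\|\le1$, we get $\langle Sf_s,f_s\rangle\to-1$. By the proof of Theorem D, $S$ has norm at most $q^{-s/2}$ on the proper products. Hence $\|\mathrm{pr}_df_s\|\to1$, while $\|f_s\|\to1$. ∎
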